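\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Ha}{\mathfrak H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Leray's problem for the stationary Navier--Stokes equations in arbitrary plane and generic spatial domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider steady viscous incompressible flow with large boundary data whose fluxes are restricted only by incompressibility. We prove existence in every bounded plane or axially symmetric open set, with no boundary regularity and any number of holes. We also prove two three-dimensional theorems that assume no symmetry. The Dirichlet problem is solvable for all data in a generic domain, in the sense of Baire category for uniform deformations. In every smooth domain the problem is solvable under Navier's condition with any sufficiently small positive slip length. The Dirichlet problem in a prescribed smooth spatial domain remains open. The proofs use the velocity, multiplied by a monotone function of the total head pressure, as a test field.
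\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n=2,3$, be a bounded open set. We study the problem
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
-\nu\Delta u+(u\cdot\nabla)u+\nabla p&=&f&\text{in }\Omega,\\
\dv u&=&0&\text{in }\Omega,\\
u&=&a&\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
If $\Omega$ is a Lipschitz domain with boundary components $\Gamma_0,\dots,\Gamma_N$ and outward normal $\n$, a solution can exist only when
\begin{equation}\label{flux}
\sum_{j=0}^N\mathcal F_j=0,\qquad \mathcal F_j=\int_{\Gamma_j}a\cdot\n\,dS .
\end{equation}
Leray \cite{Leray} solved \eqref{NS} when every $\mathcal F_j$ vanishes. \emph{Leray's problem} asks whether \eqref{flux} alone suffices.

Early answers required small fluxes (see \cite{Galdi,KY}) or, in the plane, a mirror symmetry \cite{Amick}. The classical method of extending $a$ fails for general fluxes \cite{Tak}. Korobkov, Pileckas and Russo \cite{KPR} solved the problem in plane and axially symmetric domains of class $C^2$, for $a\in W^{3/2,2}$ and $f\in W^{1,2}$. Their monograph \cite{KPRbook} allows $f\in L^2$, and Korobkov, Lyu and Weng \cite{KLW} treat helical flows. Recently Zhang \cite{Zhang} reached plane and axially symmetric Lipschitz domains with finitely many boundary components, $a\in W^{1/2,2}$ and $f\in W^{-1,2}$. In all these large-flux theorems the flow depends on two variables only.

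To allow irregular boundaries, we describe the boundary value by a field $A\in W^{1,2}(\R^n)$ with $\dv A=0$ in $\Omega$. Let $V(\Omega)$ be the closure in $W^{1,2}$ of the set $C^\infty_{0,\sigma}(\Omega)$ of smooth solenoidal fields with compact support in $\Omega$. A \emph{weak solution with data $(A,f)$} is a field $u=A+w$, $w\in V(\Omega)$, such that
\begin{equation}\label{weak}
\nu\int_\Omega\nabla u\cdot\nabla\phi\,dx-\int_\Omega(u\otimes u)\cdot\nabla\phi\,dx=\langle f,\phi\rangle\qquad\forall\phi\in V(\Omega).
\end{equation}
In a Lipschitz domain every $a\in W^{1/2,2}(\partial\Omega)$ satisfying \eqref{flux} is the trace of such an $A$, and this is the usual definition. So our first theorem contains the existence theorems of \cite{KPR,Zhang}, and removes their assumptions on the boundary.

\begin{theo}\label{T1}
Let $\Omega\subset\R^2$ be any bounded open set, $\nu>0$, $f\in V(\Omega)'$, and let $A\in W^{1,2}(\R^2)$ be solenoidal in $\Omega$. Then \eqref{NS} has a weak solution.

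The same holds in $\R^3$ if $\Omega$, $A$ and $f$ are axially symmetric. The solution is then axially symmetric, and can be chosen without swirl if the data have none.
\end{theo}

The other two theorems assume no symmetry. In the first we keep the Dirichlet condition and let the wall move slightly. Fix a smooth bounded domain $\Omega_*\subset\R^3$, of any topology, and an open ball $B\supset\overline\Omega_*$. Let $\X$ be the completion of the set of smooth diffeomorphisms of $\R^3$ equal to the identity outside $B$, in the metric
\[
d(T,T')=\sup|T-T'|+\sup|T^{-1}-T'^{-1}|.
\]
The elements of $\X$ are homeomorphisms. Put $\Omega_T=T(\Omega_*)$.

\begin{theo}\label{T2}
There is a dense $G_\delta$ set of $T\in\X$ for which problem \eqref{NS} in $\Omega_T$ has a weak solution for every $\nu>0$, every $f\in L^2(\Omega_T)$ and every $A\in W^{2,2}(\R^3)$ solenoidal in $\Omega_T$.

More precisely, for each $M$ there is an open dense set $\X_M\subset\X$ such that, for $T\in\X_M$, a solution exists whenever $\nu^{-1}\|A\|_{W^{2,2}}+\nu^{-2}\|f\|_{L^2}\le M$.
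\end{theo}

The set $\X_M$ contains a dense set of diffeomorphisms, and for these $\Omega_T$ is smooth. No deformation joins two boundary components. All fluxes compatible with \eqref{flux} occur: take for $A$ the field of point sources placed in the holes, cut off near the sources and at infinity.

In the last theorem we keep the wall and replace $u=a$ by Navier's condition with slip length $\ell$:
\begin{equation}\label{slip}
(u-a)\cdot\n=0,\qquad (u-a)_\tau+\ell\,\big[(\nabla u+\nabla u^{\top})\n\big]_\tau=0\quad\text{on }\partial\Omega .
\end{equation}
Here $\tau$ marks the tangential part, and $\ell=0$ is the Dirichlet condition.

\begin{theo}\label{T3}
Let $\Omega\subset\R^3$ be any smooth bounded domain, let $\kappa$ be the largest principal curvature of $\partial\Omega$ (taken positive for a ball), and let $0<\ell_0<1/(2\kappa)$. Let $\nu>0$ and $f\in L^2(\Omega)$, and let $a\in W^{3/2,2}(\partial\Omega)$ satisfy \eqref{flux}. Then for every $\ell\in(0,\ell_0]$ the Navier--Stokes system with condition \eqref{slip} has a solution $u\in W^{2,2}(\Omega)$. All such solutions satisfy $\|u\|_{W^{1,2}}\le C/\ell$, with $C$ independent of $\ell$.
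\end{theo}

Galdi and Yamamoto \cite{GY} proved existence in the plane under the corresponding curvature condition. They point out that their argument does not apply directly in space, even when all $\mathcal F_j$ vanish.

We do not solve Leray's problem in a prescribed smooth spatial domain with $\ell=0$. Remark~\ref{open} identifies an estimate that would do so.

The proofs use Leray's argument by contradiction, which produces a solution of the Euler equations with total head pressure $\Phi$. From \cite{KPR} we take the idea of an integral maximum principle for the head pressure. Tests with functions of the head pressure also occur in the work of Frehse and R\r u\v zi\v cka \cite{FR}. We show that
\[
\int h'(\Phi)|\nabla\Phi|^2\,dx\le2\int h(\Phi)\,|A|\,|\nabla\Phi|\,dx
\]
for nonnegative increasing $h$, and that this forces $\Phi$ to be constant. We need no curves separating the boundary components, which is why the method can work in space.

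For Theorem~\ref{T1} we approximate $h(\Phi)$ by first integrals of the viscous flows, in the spirit of the Prandtl--Batchelor argument \cite{Bat}. In space there is an error term at the wall, which either slip or a thin porous layer removes. We then imitate the layer by a deformation of the wall, using the homogenization of small spheres \cite{MK,Allaire}.

Section~2 contains the auxiliary results. Theorem~\ref{T1} is proved in Section~3, and Theorems~\ref{T3} and~\ref{T2} in Section~4.

\section{Notation and auxiliary results}

\subsection{Conventions and standard facts}

Replacing $(u,A,f)$ by $(u/\nu,A/\nu,f/\nu^2)$, we assume $\nu=1$. We write $\|\cdot\|_q$ for the $L^q$ norm and extend elements of $V(\Omega)$ by zero. In vector products, plane fields are regarded as spatial fields. All domains lie in a fixed ball $B$.

We use the following facts from \cite{Galdi,Temam}. A field that annihilates $C^\infty_{0,\sigma}$ is a gradient. In a bounded Lipschitz domain $G$, the space $V(G)$ consists of all solenoidal fields in $W^{1,2}_0(G)$. Moreover, if $\nabla q\in W^{-1,2}(G)$, then $q\in L^2(G)$ and
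\begin{equation}\label{necas}
\|q-q_G\|_{L^2(G)}\le C\|\nabla q\|_{W^{-1,2}(G)},
\end{equation}
where $q_G$ is the mean of $q$. If $G$ is smooth, every $a\in W^{3/2,2}(\partial G)$ satisfying \eqref{flux} has a solenoidal $W^{2,2}$ extension. In that case weak solutions with $A\in W^{2,2}$ and $f\in L^2$ satisfy $u\in W^{2,2}(G)$ and $p\in W^{1,2}(G)$.

\subsection{A maximum principle in integral form}

Let $\M$ be the set of smooth $h:\R\to[0,\infty)$ such that $h'\ge0$ and $h'$ has compact support. If $h\in\M$ and Sobolev functions $\Phi_k$ converge a.e.\ to a Sobolev function $\Phi$ in an open set, then on that set
\begin{equation}\label{lsc}
\int h'(\Phi)|\nabla\Phi|^2\,dx\le\liminf_{k\to\infty}\int h'(\Phi_k)|\nabla\Phi_k|^2\,dx .
\end{equation}
Indeed, these are the Dirichlet integrals of the compositions with a bounded primitive of $\sqrt{h'}$.

The next lemma adapts the classical proof of the weak maximum principle \cite[Theorem~8.1]{GT} to functions that may be unbounded.

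\begin{lem}\label{MP}
Let $G\subset\R^n$, $n=2,3$, be a bounded Lipschitz domain, $\Phi\in W^{1,3/2}(G)$ and $0\le b\in L^6(G)$. If
\begin{equation}\label{key}
\int_Gh'(\Phi)|\nabla\Phi|^2\,dx\le\int_Gh(\Phi)\,b\,|\nabla\Phi|\,dx\qquad\forall h\in\M,
\end{equation}
then $\Phi$ is constant.
\end{lem}

\begin{proof}
Put $Y(t)=\int_{\{\Phi>t\}}b|\nabla\Phi|\,dx$. Since $\nabla\Phi=0$ a.e.\ on each level set, $Y$ is continuous. It decreases to zero as $t\to\infty$.

Suppose that $Y(t_0)>0$ for some $t_0>\operatorname{ess\,inf}\Phi$. Choose $t_0<t_1<\dots$ with $Y(t_j)=2^{-j}Y(t_0)$, and set
\[
E_j=\{t_j<\Phi<t_{j+1}\},\qquad d_j=t_{j+1}-t_j,\qquad \mu_j=|\{\Phi>t_j\}|.
\]
H\"older's inequality gives
\begin{equation}\label{low}
2^{-j}Y(t_0)\le\|b\|_6\|\nabla\Phi\|_{3/2}\,\mu_j^{1/6}.
\end{equation}
In \eqref{key} take $h=0$ on $(-\infty,t_j]$ and let $h'$ increase to the indicator of $(t_j,t_{j+1})$. We get
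\[
\int_{E_j}|\nabla\Phi|^2\,dx\le d_jY(t_j)=2d_j\int_{E_j}b|\nabla\Phi|\,dx ,
\]
whence $\|\nabla\Phi\|_{L^2(E_j)}\le2d_j\|b\|_6|E_j|^{1/3}$.

The functions $\min\{(\Phi-t_j)_+,d_j\}$ vanish on the fixed set $\{\Phi\le t_0\}$, which has positive measure. The Sobolev--Poincar\'e inequality therefore yields $d_j\mu_{j+1}^{1/6}\le Cd_j|E_j|^{1/3}$, that is,
\[
\mu_{j+1}\le C|E_j|^2\le C\mu_j^2 .
\]
The sets $E_j$ are disjoint, so $|E_j|\to0$. Hence $\mu_j\to0$, and then $\mu_{j+1}/\mu_j\to0$. This contradicts \eqref{low}. Thus $b|\nabla\Phi|=0$ a.e., and \eqref{key} gives $\nabla\Phi=0$.
\end{proof}

\subsection{Level sets of Sobolev functions}

We use the following theorem of Bourgain, Korobkov and Kristensen \cite{BKK}; see also \cite[Section~2.2]{KPR}. The symbol $\Ha^1$ denotes one-dimensional Hausdorff measure.

\begin{theo}\label{Sard}
Let $Q\subset\R^2$ be a rectangle and $\psi\in W^{2,1}(Q)$. Then $\psi$ is continuous. At $\Ha^1$-a.e.\ point it is differentiable, with derivative equal to the precise representative of $\nabla\psi$. It maps $\Ha^1$-null sets, and the set of its critical points, to null sets. For a.e.\ $t$, the set $\psi^{-1}(t)$ is a finite disjoint union of $C^1$ cycles and $C^1$ arcs ending on $\partial Q$, and the restriction of $\nabla\psi$ to it is continuous and nowhere zero.
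\end{theo}

We also use the coarea formula for Sobolev functions \cite{MSZ}.

\subsection{Leray's argument}\label{Lerayarg}

Taking $\phi=w$ in \eqref{weak} gives
\begin{equation}\label{energy}
\|\nabla w\|_2^2\le C(1+\|w\|_4^2),
\end{equation}
where $C$ depends only on $B$ and on bounds for $\|A\|_{W^{1,2}}$ and $\|f\|_{V'}$.

\begin{lem}\label{degree}
Let $R>0$. Suppose that for no $t\in[0,1]$ is there a weak solution with data $(tA,tf)$ and $\|w\|_4=R$. Then there is a weak solution with data $(A,f)$. If $\Omega$ and the data are invariant under a compact group of isometries, the same is true within the class of invariant solutions.
\end{lem}

\begin{proof}
For $w\in L^4$ let $\mathcal T_tw\in V(\Omega)$ solve the Stokes problem obtained from \eqref{weak}, with data $(tA,tf)$, by freezing $u=tA+w$ in the quadratic term. Since $V(\Omega)$ embeds compactly in $L^4$, the maps $\mathcal T_t$ form a compact homotopy. They preserve invariant fields.

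The energy identity shows that $w=s\mathcal T_0w$, $0\le s\le1$, implies $w=0$. Hence the Leray--Schauder degree of $I-\mathcal T_1$ in the ball $\{\|w\|_4<R\}$ is one.
\end{proof}

Each contradiction argument below starts from solutions $A_k+\widehat w_k$ with bounded data $(A_k,f_k)$, and numbers $\e_k\to0+$ such that $w_k=\e_k\widehat w_k$ is bounded in $W^{1,2}$. We always put
\[
u_k=w_k+\e_kA_k,\qquad\omega_k=\curl u_k .
\]
Along a subsequence, $w_k\rightharpoonup v$ and $A_k\rightharpoonup A$ in $W^{1,2}$, the convergence is strong in $L^4$ on bounded sets, and
\begin{equation}\label{weaklim}
u_k\times\omega_k\rightharpoonup E,\quad w_k\times\omega_k\rightharpoonup E\quad\text{in }L^{3/2},\qquad E:=v\times\curl v .
\end{equation}
We shall use the pointwise identities
\begin{equation}\label{point}
\begin{aligned}
\omega_k\cdot\curl(gw_k)&=g|\curl w_k|^2+\e_kg\curl A_k\cdot\curl w_k+\nabla g\cdot(w_k\times\omega_k),\\
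w_k\cdot(u_k\times\omega_k)&=-\e_kA_k\cdot(u_k\times\omega_k).
\end{aligned}
\end{equation}

\section{The plane and axially symmetric cases}

Throughout this section we suppose that the solutions (axially symmetric if $n=3$) are unbounded for some bounded set of data. We normalize $\|\nabla w_k\|_2=\|\curl w_k\|_2=1$. Then \eqref{weak} becomes
\begin{equation}\label{scaled}
\e_k\int\omega_k\cdot\curl\phi\,dx=\int(u_k\times\omega_k)\cdot\phi\,dx+\e_k^2\langle f_k,\phi\rangle\qquad\forall\phi\in V(\Omega).
\end{equation}
In the limit, $E$ annihilates $C^\infty_{0,\sigma}(\Omega)$. Also $v=E=0$ a.e.\ outside $\Omega$. Taking $\phi=w_k$ and using \eqref{point}, we find
\begin{equation}\label{one}
\int A\cdot E\,dx=-1 .
\end{equation}

\subsection{The limit solution of the Euler equations}

If $n=2$, put $P=\R^2$ and $\rho=1$. If $n=3$, use cylindrical coordinates $(r,\theta,z)$, center $B$ at the origin, and put $P=\{(r,z):r>0\}$ and $\rho=r$. We identify functions on $P$ with axially symmetric functions. We write $dy$ for area in $P$, and $dx$ for Lebesgue measure in $\R^n$. Let $\mathcal O=\Omega\cap P$.

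Averaging over rotations shows that an axially symmetric element of $V(\Omega)$ is a limit of axially symmetric fields in $C^\infty_{0,\sigma}(\Omega)$. In either dimension, a field $w\in V(\Omega)$ with the required symmetry has a stream function $\psi\in W^{2,2}_{\rm loc}(P)$. It vanishes outside $B$ and satisfies $\nabla^\perp\psi=\rho w'$, where $w'$ is the part of $w$ tangent to $P$.

For $n=3$ we have $\psi=\int_0^rs\,w_z(s,z)\,ds$, so the trace theorem on horizontal planes gives $|\psi|\le Cr\|w\|_{W^{1,2}}$. Consequently, in both cases, weak convergence of the fields implies that their stream functions converge uniformly on $P$, and in $W^{1,q}_{\rm loc}(P)$ for all $q<\infty$.

From now on $\psi_k$ and $\psi$ are the stream functions of $w_k$ and $v$. The sets $\{|\psi|\ge\delta\}$, $\delta>0$, are compact in $P$. Let $Z$ be the set where $\psi$ is not differentiable or $\nabla\psi=0$. By Theorem~\ref{Sard}, $\psi(Z)$ is a null set.

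The field $\nabla\psi$ is a $W^{1,2}_{\rm loc}$ limit of smooth fields vanishing outside $\mathcal O$. A subsequence of these converges quasi-everywhere, hence $\Ha^1$-a.e., so $\nabla\psi=0$ at $\Ha^1$-a.e.\ point of $P\setminus\mathcal O$. Thus $\psi(P\setminus\mathcal O)$ is null as well. It follows that for a.e.\ $t$ the set $\psi^{-1}(t)$ consists of finitely many disjoint $C^1$ cycles lying in $\mathcal O$. The phrase ``on almost every cycle'' will mean ``$\Ha^1$-a.e.\ on each cycle of $\psi^{-1}(t)$, for a.e.\ $t$''.

The next lemma is a form of Bernoulli's law (cf.\ \cite{KPR}). The level-by-level argument is of the kind used in \cite{ABC}.

\begin{lem}\label{Bern}
Let $X\in L^{3/2}_{\rm loc}(P;\R^2)$ be curl-free in $\mathcal O$, with $X\cdot\nabla^\perp\psi=0$ a.e. Write $X=\lambda\nabla\psi+1_ZX$, where $\lambda=0$ on $Z$. Then $\lambda$ is constant on almost every cycle, and $\lambda\nabla\psi$ is curl-free in $P$.
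\end{lem}

\begin{proof}
For $\zeta\in C_0^\infty(\mathcal O)$ and $\beta\in C^\infty_0(\R)$,
\[
0=\int_PX\cdot\nabla^\perp(\beta(\psi)\zeta)\,dy=\int_P\beta(\psi)\,X\cdot\nabla^\perp\zeta\,dy .
\]
So the image of the measure $X\cdot\nabla^\perp\zeta\,dy$ under $\psi$ is zero. The contribution of $Z$ to this image is singular, because $\psi(Z)$ is null. By the coarea formula, the contribution of $P\setminus Z$ has density
\[
t\longmapsto-\int_{\psi^{-1}(t)}\lambda\,\partial_s\zeta\,d\Ha^1,
\]
where $\partial_s$ is the derivative along $\nabla^\perp\psi/|\nabla\psi|$. This density must vanish a.e. Letting $\zeta$ run through a countable dense subset of $C^1_0(\mathcal O)$, we see that $\lambda$ is constant on almost every cycle.

The same density then vanishes for every $\zeta\in C_0^\infty(P)$. Integrating it in $t$ proves the second assertion.
\end{proof}

\begin{lem}\label{Elam}
We have $E=\lambda\nabla\psi$, where $\lambda$ is constant on almost every cycle.
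\end{lem}

\begin{proof}
Test $E$ with $\rho^{-1}\nabla^\perp\zeta$ and, if $n=3$, with $\zeta e_\theta$, where $\zeta\in C_0^\infty(\mathcal O)$. This shows that $E$ is tangent to $P$ and curl-free in $\mathcal O$. Since $E\cdot v=0$, Lemma~\ref{Bern} applies to $E$. It remains to prove that $1_ZE=0$. For $n=2$ this is clear, as $v=0$ a.e.\ on $Z$.

For $n=3$ put $\Gamma=rv_\theta$ and $X=\Gamma\nabla\Gamma$. Then
\[
E=(\curl v)_\theta\,v'\times e_\theta+r^{-2}X-r^{-1}(v'\cdot\nabla\Gamma)\,e_\theta .
\]
Hence $v'\cdot\nabla\Gamma=0$, and Lemma~\ref{Bern} applies to the gradient field $X$ too. Consequently $X^0=1_ZX$ is curl-free in $P$, while $r^{-2}X^0=1_ZE$ is curl-free in $\mathcal O$.

Comparing the two curls gives $X^0_z=0$ in $\mathcal O$. Outside $\mathcal O$ we have $X=0$ a.e. Therefore $\partial_zX^0_r=\partial_rX^0_z=0$ in $P$. Since $X^0$ vanishes for large $|z|$, it is zero.
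\end{proof}

\subsection{Obtaining a contradiction}

Let $\Lambda$ be the linear span of the functions $\beta(\psi)1_W$, where $W$ is a connected component of $\{t_1<\psi<t_2\}$, $0\notin[t_1,t_2]$, and $\beta\in C_0^\infty(t_1,t_2)$.

\begin{lem}\label{first}
For each $\alpha\in\Lambda$ there is $g\in W^{1,2}_0(B)$ such that $\nabla g=\alpha\nabla\psi$ and
\begin{equation}\label{ineqg}
\int h'(g)\,\alpha\lambda|\nabla\psi|^2\,dx\le\int h(g)\,|A|\,|E|\,dx\qquad\forall h\in\M .
\end{equation}
\end{lem}

\begin{proof}
Write $\alpha=\sum_i\beta_i(\psi)1_{W_i}$. Let $\tilde\psi$ be any stream function sufficiently close to $\psi$ in the uniform norm. Then $\beta_i(\tilde\psi)$ vanishes near $\partial W_i$, so the field $\sum_i\beta_i(\tilde\psi)1_{W_i}\nabla\tilde\psi$ is curl-free and compactly supported in $P$. It is therefore the gradient of a function $g[\tilde\psi]$ supported in a fixed compact subset of $P\cap B$.

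Put $g=g[\psi]$ and $g_k=g[\psi_k]$. Then $g_k\to g$ in $W^{1,q}$ for all $q<\infty$, and hence uniformly.

For large $k$ the field $h(g_k)w_k$ belongs to $V(\Omega)$. To see this, approximate $w_k$ by symmetric fields $\tilde w\in C^\infty_{0,\sigma}(\Omega)$ with stream functions $\tilde\psi$. Since $\tilde w\cdot\nabla g[\tilde\psi]=0$, the fields $h(g[\tilde\psi])\tilde w$ lie in $C^\infty_{0,\sigma}(\Omega)$. They converge to $h(g_k)w_k$ in $W^{1,2}$.

The fields $h(g_k)w_k$ are bounded in $W^{1,2}$. Inserting them in \eqref{scaled} and using \eqref{point}, we obtain
\begin{multline*}
\int h(g_k)|\curl w_k|^2\,dx+\int h'(g_k)\nabla g_k\cdot(w_k\times\omega_k)\,dx\\
=-\int h(g_k)A_k\cdot(u_k\times\omega_k)\,dx+O(\e_k).
\end{multline*}
Drop the first term and pass to the limit by \eqref{weaklim}. Since $\nabla g\cdot E=\alpha\lambda|\nabla\psi|^2$, this gives \eqref{ineqg}.
\end{proof}

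The measure $d\mu=(1+|\lambda|)|\nabla\psi|^2\,dx$ is finite, because $|\lambda||\nabla\psi|^2\le C|E||v|$.

\begin{lem}\label{dense}
A bounded function that is constant on almost every cycle belongs to the closure of $\Lambda$ in $L^2(\mu)$.
\end{lem}

\begin{proof}
Let $\sigma$ be the difference between the function and its projection onto that closure. Elements of $\Lambda$ are constant on cycles. By the coarea formula, $\sigma$ is also constant on almost every cycle.

Consider the countably many sets $W$ that correspond to rational $t_1,t_2$. For each of them, orthogonality and the coarea formula give
\[
\int_{W\cap\psi^{-1}(t)}\sigma\,(1+|\lambda|)\,|\nabla\psi|\,\rho\,d\Ha^1=0\quad\text{for a.e. }t\in(t_1,t_2).
\]
Each cycle $\mathcal C$ of a level $t\ne0$ equals $W\cap\psi^{-1}(t)$ for one of these $W$. Indeed, take a neighborhood $U$ of $\mathcal C$, with compact closure in $P$, such that $\overline U\cap\psi^{-1}(t)=\mathcal C$. Then take $t_1,t_2$ so close to $t$ that $\psi\notin(t_1,t_2)$ on $\partial U$.

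Thus $\sigma=0$ on almost every cycle, that is, $\mu$-a.e.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\lambda_j$ be the truncation of $\lambda$ at $\pm j$. By Lemma~\ref{dense}, it is the $L^2(\mu)$ limit of a sequence in $\Lambda$. The corresponding functions $g$ of Lemma~\ref{first} converge in $W^{1,2}_0(B)$ to a function $\Phi_j$ with $\nabla\Phi_j=\lambda_j\nabla\psi$. Passing to the limit in \eqref{ineqg} and using $\lambda_j^2\le\lambda_j\lambda$, we get
\[
\int h'(\Phi_j)|\nabla\Phi_j|^2\,dx\le\int h(\Phi_j)\,|A|\,|E|\,dx .
\]
By dominated convergence, $\nabla\Phi_j\to E$ in $L^{3/2}$. Hence $\Phi_j\to\Phi$ in $W^{1,3/2}_0(B)$, with $\nabla\Phi=E$. By \eqref{lsc}, $\Phi$ satisfies \eqref{key} in $B$ with $b=|A|$. Lemma~\ref{MP} gives $E=0$, contrary to \eqref{one}.

So the solutions are bounded for bounded data, and Lemma~\ref{degree} applies. For flows without swirl, add a reflection in a meridian plane to the symmetry group.
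\end{proof}

\section{The general spatial case}

\subsection{An identity for the total head pressure}

Let $G\subset\R^3$ be a smooth bounded domain. Consider a sequence as in Subsection~\ref{Lerayarg}, where now $A_k$ is bounded in $W^{2,2}(G)$, $w_k\in W^{2,2}(G)$, and $w_k\cdot\n=0$ on $\partial G$. Suppose that
\[
-\e_k\Delta u_k+(u_k\cdot\nabla)u_k+\nabla p_k=F_k,\qquad \|F_k\|_2\to0 .
\]
The total head pressure $\Phi_k=p_k+\frac12|u_k|^2\in W^{1,2}(G)$, normalized to have mean zero, satisfies
\begin{equation}\label{Lamb}
\nabla\Phi_k=u_k\times\omega_k-\e_k\curl\omega_k+F_k .
\end{equation}
By \eqref{necas}, $\Phi_k$ is bounded in $L^2(G)$. Since $\Delta\Phi_k=\dv(u_k\times\omega_k+F_k)$, it is also bounded in $W^{1,3/2}_{\rm loc}(G)$. Along a subsequence, therefore,
\begin{equation}\label{Phi}
\Phi_k\to\Phi\ \text{ a.e.},\qquad\Phi\in W^{1,3/2}(G),\qquad\nabla\Phi=E .
\end{equation}

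Let $g_k$ be uniformly bounded functions belonging to $W^{1,2}(G)$. Multiply \eqref{Lamb} by $\e_k^{-1}g_kw_k$, integrate the viscous term by parts, and use \eqref{point}. Then substitute for $w_k\times\omega_k$ from \eqref{Lamb}. Omitting the index $k$, we obtain
\begin{multline}\label{main}
\int_Gg|\curl w|^2\,dx+\int_G\nabla g\cdot(\nabla\Phi+\e\curl\omega+r)\,dx+\int_{\partial G}g\,(\n\times\omega)\cdot w\,dS\\
=-\int_GgA\cdot(u\times\omega)\,dx+\frac1\e\int_Gg\,(F-\nabla\Phi)\cdot w\,dx+O(\e).
\end{multline}
Here $r_k=-F_k-\e_kA_k\times\omega_k\to0$ in $L^2$, because $A_k$ is bounded in $L^\infty$.

For $h\in\M$ we denote by $H$ a primitive of $h$.

\subsection{Navier's boundary condition}

Let $\Omega$ and $\ell_0$ be as in Theorem~\ref{T3}. Let $A\in W^{2,2}(\Omega)$ be a solenoidal extension of $a$, and put $w=u-A$. Let $S$ be the shape operator, defined by $S\tau=\partial_\tau\n$. For a tangent vector $\tau$ we have
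\[
\tau\cdot(\nabla u+\nabla u^\top)\n=\tau\cdot(\curl u\times\n)+2\,\n\cdot\partial_\tau u,\qquad
\n\cdot\partial_\tau w=-Sw\cdot\tau .
\]
So for $\ell>0$ condition \eqref{slip} reads
\begin{equation}\label{slip2}
w\cdot\n=0,\qquad\n\times\curl u=(\ell^{-1}-2S)w+b,
\end{equation}
where the tangent field $b$ is given by $b\cdot\tau=2\,\n\cdot\partial_\tau A$. In particular $\|b\|_{W^{1/2,2}}\le C\|A\|_{W^{2,2}}$.

For solenoidal $w$ tangent to the boundary,
\[
\|\nabla w\|_2^2=\|\curl w\|_2^2-\int_{\partial\Omega}Sw\cdot w\,dS.
\]
With Friedrichs' inequality this gives
\begin{equation}\label{coer}
\|w\|^2_{W^{1,2}(\Omega)}\le C\big(\|\curl w\|_2^2+\|w\|^2_{L^2(\partial\Omega)}\big).
\end{equation}

\begin{lem}\label{wall}
Let $0\le\ell\le\ell_0$ and $\|A\|_{W^{2,2}}+\|f\|_2\le M$. Every solution $u\in W^{2,2}(\Omega)$ of the Navier--Stokes system with condition \eqref{slip} satisfies
\begin{equation}\label{wallest}
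\|w\|_{W^{1,2}(\Omega)}^2\le C(\Omega,\ell_0,M)\big(1+\|\n\times\curl u\|_{W^{1/2,2}(\partial\Omega)}\big).
\end{equation}
\end{lem}

\begin{proof}
Otherwise we obtain a sequence as in the preceding subsection, with $G=\Omega$ and
\[
F_k=\e_k^2f_k,\qquad\|w_k\|_{W^{1,2}}=1,\qquad\e_k\|\n\times\omega_k\|_{W^{1/2,2}(\partial\Omega)}\to0 .
\]
Choose $W_k$ with the same tangential trace as $\omega_k$ and with $\e_k\|W_k\|_{W^{1,2}(\Omega)}\to0$. Take $g_k=h(\Phi_k)$ in \eqref{main}, where $h\in\M$.

Since $\n\times(\omega_k-W_k)=0$ on $\partial\Omega$, the field $\curl(\omega_k-W_k)$ is orthogonal to gradients. The second integral in \eqref{main} therefore equals
\[
\int h'(\Phi_k)\nabla\Phi_k\cdot(\nabla\Phi_k+\e_k\curl W_k+r_k)\,dx\ge\frac12\int h'(\Phi_k)|\nabla\Phi_k|^2\,dx-o(1).
\]
Put $c_0=\ell_0^{-1}-2\kappa>0$. By \eqref{slip2},
\[
(\n\times\omega_k)\cdot w_k\ge c_0|w_k|^2-\e_k|b_k||w_k|\quad\text{on }\partial\Omega.
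\]
This also holds when the slip length is zero, since then $w_k=0$ on $\partial\Omega$. Finally,
\[
\int g_kw_k\cdot\nabla\Phi_k\,dx=\int w_k\cdot\nabla H(\Phi_k)\,dx=0 .
\]
Thus \eqref{main}, \eqref{weaklim} and \eqref{Phi} give
\begin{multline}\label{slipineq}
\int_\Omega g_k|\curl w_k|^2\,dx+c_0\int_{\partial\Omega}g_k|w_k|^2\,dS+\frac12\int_\Omega h'(\Phi_k)|\nabla\Phi_k|^2\,dx\\
\le-\int_\Omega h(\Phi)A\cdot\nabla\Phi\,dx+o(1).
\end{multline}
By \eqref{lsc}, $\Phi$ satisfies \eqref{key} with $2|A|$ in the role of $b$. So $\nabla\Phi=0$ by Lemma~\ref{MP}. Now \eqref{slipineq} with $h\equiv1$ and \eqref{coer} give $\|w_k\|_{W^{1,2}}\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By \eqref{slip2}, the right side of \eqref{wallest} is at most $C(1+\ell^{-1}\|w\|_{W^{1,2}})$. Hence $\|u\|_{W^{1,2}}\le C/\ell$, uniformly for the data $(ta,tf)$, $0\le t\le1$.

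Fix $\ell>0$. The Stokes system with force $F\in L^2$ and condition \eqref{slip} has a unique solution $u\in W^{2,2}$, and $\|u\|_{W^{2,2}}\le C_\ell(\|F\|_2+\|a\|_{W^{3/2,2}})$; see \cite{BdV,AACG}. Since
\begin{equation}\label{interp}
\|(u\cdot\nabla)u\|_2\le C\|u\|_{W^{1,2}}^{3/2}\|u\|_{W^{2,2}}^{1/2},
\end{equation}
our solutions are bounded in $W^{2,2}$.

The map that sends $u$ to the Stokes solution with force $tf-(u\cdot\nabla)u$ and datum $ta$ is compact in $W^{1,4}(\Omega)$. For zero data and any multiple of the convective term, the energy identity leaves only the zero solution. The degree argument of Lemma~\ref{degree}, applied in a large ball of $W^{1,4}$, gives a solution for $t=1$.
\end{proof}

\subsection{A wall covered by a porous layer}

Let $G\subset\R^3$ be a smooth bounded domain. Take $\delta>0$ so small that
\[
L=\{x\in G:\dist(x,\partial G)<\delta\}
\]
is a union of smooth collars $L_0,\dots,L_N$ with disjoint closures, one for each boundary component. Call $(A,f)$ \emph{$M$-admissible} in a domain if $A$ is solenoidal there and $\|A\|_{W^{2,2}(\R^3)}+\|f\|_2\le M$. For $m>0$ consider the Brinkman problem
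\begin{equation}\label{Br}
-\Delta u+(u\cdot\nabla)u+\nabla p+m1_Lw=f\ \text{ in }G,\qquad u=A+w,\quad w\in V(G).
\end{equation}

Lemma~\ref{degree} does not need a bound for all solutions. It needs only one sphere that contains none. We tune $m$ to the radius of that sphere.

\begin{lem}\label{gap}
Fix $G$, $\delta$ and $M$. For all large $R$, problem \eqref{Br} with $m=R^{5/3}$ and $M$-admissible data has no solution with $\|w\|_4=R$.
\end{lem}

\begin{proof}
Suppose that there are such solutions with $R_k\to\infty$, and put $\e_k=1/R_k$. The energy estimate \eqref{energy} holds with $m\|w\|_{L^2(L)}^2$ added on the left. After rescaling, we obtain a sequence satisfying \eqref{Lamb}--\eqref{main}, with $F_k=\e_k^2f_k-\e_k^{-2/3}1_Lw_k$ and
\begin{equation}\label{sizes}
\|w_k\|_4=1,\quad\|\nabla w_k\|_2\le C,\quad\|w_k\|_{L^2(L)}\le C\e_k^{5/6},\quad\|F_k\|_2\le C\e_k^{1/6}.
\end{equation}
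Choose $\eta\in C_0^\infty(G)$ with $0\le\eta\le1$ and $\eta=1$ near $G\setminus L$. Then $L'=\operatorname{supp}\nabla\eta$ is a compact subset of $L$.

\emph{Step 1: the head pressure is almost constant in each collar.} Interpolation gives
\[
\|u_k\|_{L^5(L)}^2\le\|u_k\|_{L^2(L)}^{1/5}\|u_k\|_6^{9/5}\le C\e_k^{1/6}.
\]
Let $c_k$ be the function on $L$ that equals, on each $L_j$, the mean of $p_k$ over $L_j$. We have
\[
\nabla p_k=\e_k\Delta u_k-\dv(u_k\otimes u_k)+F_k,
\]
so \eqref{necas} gives $\|p_k-c_k\|_{L^2(L)}\le C\e_k^{1/6}$. Next apply the interior $L^{5/2}$ estimate to the equation $\Delta p_k=-\dv\dv(u_k\otimes u_k)+\dv F_k$. Together these give
\begin{equation}\label{flat}
\|\Phi_k-c_k\|_{L^2(L)}+\|\Phi_k-c_k\|_{L^{5/2}(L')}\le C\e_k^{1/6}.
\end{equation}

\emph{Step 2: the multiplier.} For $h\in\M$ put
\[
g_k=\eta\,h(\Phi_k)+(1-\eta)\,h(c_k),
\]
where the second term is zero outside $L$. By \eqref{Phi} and \eqref{flat}, $g_k\to h(\Phi)$ in every $L^q(G)$, $q<\infty$. In \eqref{main} the boundary integral vanishes, and $\e_k^{-1}\int g_kF_k\cdot w_k\,dx\le C\e_k$.

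Since $w_k\in V(G)$, we have $\int_{L_j}w_k\cdot\nabla\eta\,dx=0$ for each $j$. Integration by parts then gives
\[
\int_Gg_kw_k\cdot\nabla\Phi_k\,dx=-\int_{L'}\big[H(\Phi_k)-H(c_k)-h(c_k)(\Phi_k-c_k)\big]\,w_k\cdot\nabla\eta\,dx .
\]
As $h$ and $h'$ are bounded, the bracket is at most
\[
C\min\{|\Phi_k-c_k|,\,|\Phi_k-c_k|^2\}\le C|\Phi_k-c_k|^{5/4}.
\]
By \eqref{sizes} and \eqref{flat},
\[
\frac1{\e_k}\Big|\int_Gg_kw_k\cdot\nabla\Phi_k\,dx\Big|\le C\e_k^{-1+\frac5{24}+\frac56}=C\e_k^{1/24}\to0 .
\]

The field $\nabla g_k$ has compact support in $G$, so $\int\nabla g_k\cdot\curl\omega_k\,dx=0$. The rest of the second integral in \eqref{main} equals
\[
\int_G\eta\,h'(\Phi_k)\nabla\Phi_k\cdot(\nabla\Phi_k+r_k)\,dx+\int_{L'}\big(h(\Phi_k)-h(c_k)\big)\nabla\eta\cdot(\nabla\Phi_k+r_k)\,dx .
\]
The last integral tends to zero, because $h(\Phi_k)-h(c_k)\to0$ in $L^3(L')$ and $\nabla\Phi_k+r_k$ is bounded in $L^{3/2}(L')$. Altogether,
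\begin{equation}\label{Brineq}
\int_Gg_k|\curl w_k|^2\,dx+\frac12\int_G\eta\,h'(\Phi_k)|\nabla\Phi_k|^2\,dx\le-\int_Gh(\Phi)A\cdot\nabla\Phi\,dx+o(1).
\end{equation}

\emph{Step 3: the contradiction.} By \eqref{sizes}, $v=0$ in $L$, so $\nabla\Phi=0$ in $L$. Apply \eqref{lsc} in the interior of $\{\eta=1\}$. Then \eqref{Brineq} gives \eqref{key} in $G$ with $b=2|A|$, and Lemma~\ref{MP} gives $\nabla\Phi=0$. Taking $h\equiv1$ in \eqref{Brineq}, we get $\|\nabla w_k\|_2=\|\curl w_k\|_2\to0$. This contradicts $\|w_k\|_4=1$.
\end{proof}

\subsection{Replacing the layer by a deformation of the wall}

Keep $G$, $L$ and $m$ fixed. For a large integer $k$ put $s=1/k$ and $\varrho=ms^3/(6\pi)$. Let $x_i$ be those points of $s\mathbb Z^3$ for which the closed lattice cube of side $s$ centered at $x_i$ lies in $L$. Let $B_i$ be the closed ball of radius $\varrho$ centered at $x_i$, and put $K_k=\bigcup_iB_i$.

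The next lemma is the classical derivation of Brinkman's term \cite{MK,Allaire}. We prove the form that we need.

\begin{lem}\label{hom}
For each $\phi\in C^\infty_{0,\sigma}(G)$ there are $\phi_k\in V(G\setminus K_k)$ such that $\phi_k\rightharpoonup\phi$ in $W^{1,2}$ and
\begin{equation}\label{homlim}
\int\nabla w_k\cdot\nabla\phi_k\,dx\to\int\nabla w\cdot\nabla\phi\,dx+m\int_Lw\cdot\phi\,dx
\end{equation}
whenever, along a subsequence, $w_k\rightharpoonup w$ in $W^{1,2}(\R^3)$, $\dv w_k=0$, and $w_k=0$ on $K_k$.
\end{lem}

\begin{proof}
Fix $\chi\in C_0^\infty(\{|y|<1/3\})$ with $\chi=1$ for $|y|\le1/4$. For a given $i$ put $y=x-x_i$ and $e=\phi(x_i)$. Outside $B_i$ define
\[
\Psi=\Big(\frac{3\varrho}{4|y|}-\frac{\varrho^3}{4|y|^3}\Big)e\times y,\qquad q=\frac{3\varrho\,e\cdot y}{2|y|^3},
\]
and inside $B_i$ put $\Psi=\frac12e\times y$ and $q=0$. Then $U=\curl\Psi$ is Stokes' flow around a ball moving with velocity $e$. It is continuous and equals $e$ in $B_i$. The distribution $-\Delta U+\nabla q$ is a measure $\sigma_i$ on $\partial B_i$, with bounded density and total mass $6\pi\varrho e=ms^3e$.

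Put $z_i=\curl(\chi(y/s)\Psi)$. Direct estimates give $\|\nabla z_i\|_2^2\le C\varrho$ and $\|z_i\|_2^2\le C\varrho^2s$. Moreover,
\[
-\Delta z_i+\nabla(\chi(y/s)q)=\sigma_i-\xi_i,
\]
where $\xi_i$ is supported in $\{s/4\le|y|\le s/3\}$ and $|\xi_i|\le C\varrho s^{-3}\le C$. The left side has integral zero, so $\int\xi_i\,dx=ms^3\phi(x_i)$. Therefore $\sum_i\xi_i\rightharpoonup m1_L\phi$ in $L^2$. Since $w_k$ is solenoidal and vanishes on $B_i$,
\[
\int\nabla w_k\cdot\nabla z_i\,dx=-\int\xi_i\cdot w_k\,dx .
\]

Next let $\Xi=\int_0^1t\,(\phi(x_i+ty)-e)\times y\,dt$. Then $\curl\Xi=\phi-e$, and $|\nabla^j\Xi|\le C|y|^{2-j}$ for $j\le2$. The field $z_i'=\curl(\chi(y/(4\varrho))\Xi)$ equals $\phi-e$ in $B_i$ and satisfies $\|z_i'\|_{W^{1,2}}^2\le C\varrho^3$.

Set $\phi_k=\phi-\sum_i(z_i+z_i')$. This field is solenoidal, has compact support in $G$ and vanishes on $K_k$. There are $O(s^{-3})$ terms, and terms with different $i$ have disjoint supports. Hence $\sum_iz_i\rightharpoonup0$ and $\sum_iz_i'\to0$ in $W^{1,2}$. Since $w_k\to w$ in $L^2(G)$, \eqref{homlim} follows.
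\end{proof}

To preserve the topology of the domain, we shall attach the balls to the wall by thin stalks.

\begin{lem}\label{lines}
If $O\subset\R^3$ is bounded and open and $\Sigma$ is a finite union of straight lines, then $V(O\setminus\Sigma)=V(O)$.
\end{lem}

\begin{proof}
Let $F\in W^{-1,2}(O)$ annihilate $C^\infty_{0,\sigma}(O\setminus\Sigma)$. Then $F=\nabla q$ in $O\setminus\Sigma$. Finitely many planes containing the lines cut any ball in $O$ into convex open pieces that avoid $\Sigma$. By \eqref{necas}, $q\in L^2$ on each piece, so $q\in L^2_{\rm loc}(O)$.

The distribution $F-\nabla q$ is locally in $W^{-1,2}$ and is supported in $\Sigma$, a set of zero capacity. Hence it vanishes, and $F$ annihilates $V(O)$. The Hahn--Banach theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Call $T\in\X$ \emph{$M$-good} if there is $R>0$ such that no weak solution in $\Omega_T$ with $M$-admissible data has $\|w\|_4=R$. Let $\X_M$ be the interior of the set of $M$-good maps. By Lemma~\ref{degree} and Baire's theorem, it suffices to prove that $\X_M$ is dense.

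Let $T\in\X$ be a diffeomorphism and put $G=\Omega_T$. Take $\delta>0$ as in the preceding subsection, and so small that the $3\delta$-neighborhood of $G$ lies in $B$. Fix $R$ and $m$ given by Lemma~\ref{gap}. We shall find a point of $\X_M$ within distance $C(T)\delta$ of $T$.

\emph{Step 1: an open set of deformations.} For large $k$, join each $B_i$ to $\partial G$ by a polygonal arc $\gamma_i\subset\overline G\cap\{|x-x_i|<2\delta\}$, so that the sets $B_i\cup\gamma_i$ are pairwise disjoint. To do this, follow the segment to the nearest boundary point, go around the other balls, and put the arcs in general position. Let $G_k=G\setminus\bigcup_i(B_i\cup\gamma_i)$.

Choose a sequence $\phi^j\in C^\infty_{0,\sigma}(G)$ that is dense in $V(G)$, and let $\phi^j_k$ be the fields of Lemma~\ref{hom}. By Lemma~\ref{lines}, after a change of less than $1/k$ in $W^{1,2}$ we may assume that $\phi_k^j\in C^\infty_{0,\sigma}(G_k)$ for $j\le k$. Such a change preserves \eqref{homlim}. Choose compact sets $Q_k\subset G_k$ containing the supports of these $k$ fields, with $|G\setminus Q_k|\to0$.

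Let $\mathcal U_k$ be the set of $T'\in\X$ such that
\begin{equation}\label{U}
Q_k\subset\Omega_{T'},\qquad\overline{\Omega_{T'}}\subset\{x:\dist(x,G)<1/k\}\setminus K_k .
\end{equation}
This set is open in $\X$.

\emph{Step 2: $\mathcal U_k$ contains a point close to $T$.} Choose pairwise disjoint connected open neighborhoods $N_i$ of the sets $B_i\cup\gamma_i$. We require that they avoid $Q_k$, lie within $1/k$ of $G$, and satisfy $N_i\subset\{|x-x_i|<3\delta\}$.

Each $N_i$ contains a ball disjoint from $\overline G$. By shrinking $B_i$ and sliding it along a path, we obtain a diffeomorphism with compact support in $N_i$ that maps $B_i$ into this ball. Let $J$ be the inverse of the product of these diffeomorphisms.

Then $J(\overline G)$ avoids $K_k$ and is contained in $\overline G\cup\bigcup_iN_i$, and $J$ fixes $Q_k$ pointwise. So $J\circ T\in\mathcal U_k$. Both $J$ and $J^{-1}$ move points by at most $6\delta$, whence
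\[
d(J\circ T,T)\le6\delta\,(1+\operatorname{Lip}T^{-1}).
\]

\emph{Step 3: for large $k$ every point of $\mathcal U_k$ is $M$-good.} Otherwise, for infinitely many $k$ there are domains $\Omega_k$ satisfying \eqref{U}, data $(A_k,f_k)$ that are $M$-admissible in $\Omega_k$, and weak solutions $A_k+w_k$ with $\|w_k\|_4=R$. Extend $f_k$ by zero. By \eqref{energy}, along a subsequence,
\[
\begin{gathered}
w_k\rightharpoonup w\ \text{ in }W^{1,2}(\R^3),\qquad w_k\to w\ \text{ in }L^4,\qquad f_k\rightharpoonup f\ \text{ in }L^2,\\
A_k\rightharpoonup A\ \text{ in }W^{2,2}(\R^3),\qquad A_k\to A\ \text{ in }W^{1,2}(B).
\end{gathered}
\]
By \eqref{U}, $w$ vanishes outside $\overline G$, so $w\in V(G)$. Since $|G\setminus Q_k|\to0$, we have $\dv A=0$ in $G$. Thus $(A,f)$ is $M$-admissible in $G$.

Insert $\phi^j_k$ in \eqref{weak} and let $k\to\infty$. Formula \eqref{homlim} handles the term containing $\nabla w_k$. Every other term pairs a strongly convergent factor with a weakly convergent one. We conclude that $w$ solves \eqref{Br}, with $\|w\|_4=R$. This contradicts Lemma~\ref{gap}.

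Hence $\mathcal U_k\subset\X_M$ for large $k$. Since $\delta$ is arbitrarily small and diffeomorphisms are dense in $\X$, the set $\X_M$ is dense.
\end{proof}

\begin{rem}\label{open}
Lemma~\ref{wall} includes the case $\ell=0$. So Leray's problem would be solved in a given smooth spatial domain by a bound
\[
\|\n\times\curl u\|_{W^{1/2,2}(\partial\Omega)}=o\big(\|u\|_{W^{1,2}(\Omega)}^2\big)\quad\text{as }\|u\|_{W^{1,2}}\to\infty,
\]
uniform for bounded data. The Stokes estimates and \eqref{interp} give only the third power of $\|u\|_{W^{1,2}}$, and we have not been able to close this gap.
\end{rem}

\end{document}
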